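\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\mbf}{\mathbf{f}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\sigmabar}{\overline{\sigma}}
\newcommand{\Lbar}{\overline{L}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
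\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\diag}{diag}

\title{A converse to the Breuil--M\'ezard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ be a $p$-adic field that is not an unramified extension of~$\bQ_2$. We prove that the special fibres of the crystalline Emerton--Gee stacks attached to the Serre weights of~$\GL_n$ form a basis of the group of top-dimensional cycles, with no restriction on~$n$, on the ramification, or on the weights. Hence the cycle map of the Breuil--M\'ezard conjecture is an isomorphism, and the conjecture implies its own converse. We deduce a corresponding statement for central division algebras. The proof uses a transversality property of the mod~$p$ Sen operator to construct, on each irreducible component, a Galois representation with no crystalline lifts of smaller weight.
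\end{abstract}

\tableofcontents

\section{Introduction.}

Let $F/\bQ_p$ be a finite extension with residue field~$\mbf$. The Breuil--M\'ezard conjecture \cite{BM02, EG14} predicts that the special fibres of the potentially semistable deformation rings of~$G_F$ satisfy every linear relation that holds between the mod~$p$ reductions of locally algebraic types for~$\GL_n(\mO_F)$. Gee--Geraghty~\cite{GG15} for $n=2$, and Dotto~\cite{Dot} in general, have shown that it implies a similar statement for~$\mO_D^\times$, where $D$ is a central division algebra over~$F$. All these statements go in one direction, from congruences between types to congruences between deformation rings. This paper is about the opposite direction: we show that no information is lost in passing from representations to cycles.

The question is best formulated on the Emerton--Gee stack~$\mX_n$ of~\cite{EG23}. The irreducible components~$\mC_a$ of its reduced substack are labelled by the Serre weights~$a$, and so are the irreducible mod~$p$ representations~$F_a$ of~$\GL_n(\mbf)$. Write $Z(\mX_n)$ for the free abelian group on the~$\mC_a$, and $R(\GL_n(\mbf))$ for the free abelian group on the~$F_a$. A regular Hodge type~$\lambda$ gives an element of each group: the cycle~$Z(\lambda)$ of the special fibre of the crystalline substack, and the reduction~$\Lbar_\lambda$ of the algebraic representation of highest weight~$\lambda$. If we choose a Hodge type~$\lambda(a)$ lifting each Serre weight, then the~$\Lbar_{\lambda(a)}$ are a basis of $R(\GL_n(\mbf))$. So there is a unique homomorphism
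\begin{displaymath}
\cyc : R(\GL_n(\mbf)) \to Z(\mX_n), \qquad \Lbar_{\lambda(a)} \mapsto Z(\lambda(a)).
\end{displaymath}
The geometric Breuil--M\'ezard conjecture asserts that $\cyc$ takes the reduction of every locally algebraic type to the corresponding cycle.

Although the two groups have the same rank, $\cyc(F_a)$ need not equal~$\mC_a$, and it is not clear that $\cyc$ is injective. The difficulty is that the Hodge--Tate weights of~$\lambda(a)$ may fill an interval of length~$p(n-1)$. This is far outside the range where reductions of crystalline representations are understood, even for $F = \bQ_p$.

\paragraph{Main results.}
We assume throughout that $p$ is odd if $F/\bQ_p$ is unramified. In Section~\ref{weights} we define an explicit order~$\preceq$ on weights, such that $a \preceq \lambda$ whenever $F_a$ occurs in~$\Lbar_\lambda$. Our main theorem says that the same order governs the cycles.

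\begin{thmintro}[see Theorem~\ref{basis}]
If $\mC_a$ occurs in~$Z(\lambda)$ then $a \preceq \lambda$, and if $\lambda$ lifts~$a$ then $\mC_a$ occurs with multiplicity one. Consequently the cycles~$Z(\lambda(a))$ are a $\bZ$-basis of~$Z(\mX_n)$, the map $\cyc$ is an isomorphism, and
\begin{displaymath}
\cyc(F_a) \in \mC_a + \sum_{a' \prec a} \bZ\,\mC_{a'}.
\end{displaymath}
\end{thmintro}

This is unconditional, and we mention two consequences. First, for every inertial type, however wildly ramified, there is a unique virtual representation of~$\GL_n(\mbf)$ for which the Breuil--M\'ezard formula holds at all~$\rhobar$ (Corollary~\ref{alltypes}). Second, the crystalline stack with Hodge--Tate weights $0, \ldots, n-1$ has irreducible and generically reduced special fibre, for every~$n$ and any amount of ramification (Corollary~\ref{weightzero}).

The theorem is deduced from the following statement about Galois representations, which is a local analogue for~$\GL_n$ of the minimality of Serre's weight in~\cite{Edi92}.

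\begin{thmintro}[see Theorem~\ref{minimalweight}]
For every Serre weight~$a$ there exists $\rhobar_a : G_F \to \GL_n(\overline{\bF}_p)$ with the following properties. If $\rhobar_a$ has a crystalline lift of Hodge type~$\lambda$, then $a \preceq \lambda$. If $\lambda$ lifts~$a$, then all crystalline lifts of Hodge type~$\lambda$ are ordinary, and their deformation ring is nonzero and formally smooth.
\end{thmintro}

\paragraph{Division algebras.}
The irreducible mod~$p$ representations of~$\mO_D^\times$ are the characters~$\chi$ of the multiplicative group of its residue field. Put $q = |\mbf|$. The transfer to~$\GL_n(\mbf)$ constructed in~\cite{Dot} does not distinguish $\chi$ from~$\chi^q$, and our results show that this is the only information that the discrete series deformation rings forget.

\begin{thmintro}[see Theorem~\ref{division}]
Assume the geometric Breuil--M\'ezard conjecture for~$\GL_n(F)$. A linear relation between the cycles of discrete series deformation rings holds for all~$\rhobar$ if and only if the corresponding combination of reductions of $\mO_D^\times$-types lies in the span of the elements $\chi - \chi^q$.
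\end{thmintro}

We do not prove the Breuil--M\'ezard conjecture itself, so this last statement is conditional, as is the main theorem of~\cite{Dot}. Nor do we compute the coefficients of~$\cyc(F_a)$ below the leading one.

\paragraph{Relation to earlier work.}
For $n = 2$ and $p>2$ the Breuil--M\'ezard cycles are computed in~\cite{CEGS}. In higher rank, cycles have been constructed for unramified~$F$ and sufficiently generic weights in \cite{LLHLM23} and~\cite{FLH}, using local models. Without genericity or a bound on ramification, the closest work is that of Bartlett--Le~Hung--Levin~\cite{BLHL}. They prove the conjecture for $n=3$ and $p \geq 5$ in minimal regular weight. A main step is that, when $3$ divides the ramification index, a resolution of the crystalline stack of that weight has irreducible and reduced special fibre. They also report a computation of all the cycles for~$\GL_3(\bQ_p)$, due to Le, Le~Hung, Levin and Morra, whose outcome has the triangular shape above.

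Our method does not involve local models. A crystalline lift of~$\rhobar$ gives a lattice in the \'etale $\varphi$-module of~$\rhobar$, and the Hodge type bounds the distance by which Frobenius moves this lattice; this point of view is familiar from~\cite{PR09}. Each such lattice carries Sen operators modulo~$u$. These are a shadow of the integral Sen theory of~\cite{BL22}, and are related to the truncated monodromy of~\cite{BLHL}. The new observation is that, seen from one such lattice, every other one lies in a direction stable under the Sen operators. If all stable directions are transverse to the Hodge flag then distances add, and the first lattice is the one that Frobenius moves least. We call such lattices \emph{rigid}. Most of the work goes into showing that rigid lattices exist for every Serre weight. For ramified~$F$ this comes down to a dimension count in rank two, of the kind made in~\cite{GLS15}. For unramified~$F$ the Sen operator has many stable subspaces, and we control them with the operator~$\psi$, by letting an unramified parameter tend to infinity.

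\paragraph{Structure of the article.}
Section~\ref{weights} defines the order on Serre weights. Section~\ref{lattices} recalls what we need about Breuil--Kisin and Wach modules, and proves the inequality satisfied by rigid lattices (Proposition~\ref{inequality}). Section~\ref{ordinary} treats ordinary deformations. Rigid lattices are constructed in Section~\ref{rigid}, and the main theorems are proved in Section~\ref{cycles}.

\paragraph{Notation and conventions.}
We write $e$ and~$f$ for the ramification index and residue degree of~$F$. The coefficient field $E/\bQ_p$ is finite and contains all embeddings of~$F$. It has ring of integers~$\mO$, uniformizer~$\varpi$ and residue field~$\bF$, and we enlarge it when convenient. We number the embeddings $\kappa_j : \mbf \to \bF$ by $j \in \bZ/f$ in such a way that $\kappa_j^p = \kappa_{j-1}$, and we write $\sigma | j$ if $\sigma : F \to E$ induces~$\kappa_j$.

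The cyclotomic character~$\varepsilon$ has Hodge--Tate weight~$-1$ and reduction~$\omega$. We write $H^i(V) = H^i(G_F, V)$, of dimension~$h^i(V)$. A class in~$H^1(\omega)$ is \emph{peu ramifi\'e} if it comes from $\mO_F^\times \otimes \bF$, and \emph{tr\`es ramifi\'e} otherwise. The peu ramifi\'e classes form the hyperplane orthogonal to the unramified line in~$H^1(\bF)$.

Let $\bZ^n_+$ be the set of nonincreasing $n$-tuples of integers, and $\eta = (n-1, \ldots, 1, 0)$. For $x \in \bZ^n_+$, let $S_i(x)$ be the sum of the $i$ smallest entries. The dominance order is given by $x \leq y$ if $S_i(x) \geq S_i(y)$ for all~$i$, with equality for $i = n$. A \emph{Hodge type} is an element $\lambda \in (\bZ^n_+)^{\Hom(F,E)}$, and a representation has Hodge type~$\lambda$ if its $\sigma$-labelled Hodge--Tate weights are $\lambda_\sigma + \eta$. We put $\lambda_j = \sum_{\sigma | j}\lambda_\sigma$. The crystalline lifting ring $R^\lambda_{\rhobar}$ of~\cite{Kis08} is the reduced $\mO$-flat quotient of the universal lifting ring~$R^\square_{\rhobar}$ whose points in characteristic zero are the crystalline lifts of Hodge type~$\lambda$.

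\section{Serre weights.}\label{weights}

Let $X_+ = (\bZ^n_+)^{\bZ/f}$. An element $b \in X_+$ is \emph{central} if each~$b_j$ has all its entries equal, and \emph{restricted} if $b_{j,i} - b_{j,i+1} \leq p-1$ for all $i$ and~$j$.

\begin{defn}
For $a, a' \in X_+$ we write $a \preceq a'$ if there exists $b \in X_+$ such that
\begin{equation}\label{order}
a_j + p\,b_{j-1} \leq a'_j + b_j \quad \text{for all } j.
\end{equation}
We say that $a$ and~$a'$ are \emph{equivalent} if equality holds in~(\ref{order}) for some central~$b$. A \emph{Serre weight} is an equivalence class of restricted elements. For a Hodge type~$\lambda$ we write $a \preceq \lambda$ if $a \preceq (\lambda_j)_j$, and we say that $\lambda$ \emph{lifts} a Serre weight~$a$ if $(\lambda_j)_j$ represents~$a$.
\end{defn}

The relation~$\preceq$ is transitive, as one sees by adding inequalities. Put $\hgt(a) = \sum_j\sum_{i<i'}(a_{j,i} - a_{j,i'})$.

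\begin{lemma}\label{height}
If~(\ref{order}) holds then $\hgt(a) \leq \hgt(a')$, with equality only if $a$ and~$a'$ are equivalent. Hence $\preceq$ is a partial order on Serre weights. If~(\ref{order}) holds with $a = a'$, then $b = 0$.
\end{lemma}
\begin{proof}
The function $\hgt$ is additive, nonnegative and strictly increasing for the dominance order, and it vanishes only on central elements. So~(\ref{order}) gives $\hgt(a) + (p-1)\hgt(b) \leq \hgt(a')$. If $\hgt(a) = \hgt(a')$, then $b$ is central and~(\ref{order}) is an equality. If $a = a'$, this equality reads $pb_{j-1} = b_j$ for all~$j$, and so $b = 0$.
\end{proof}

For $x \in X_+$, let $F_x = \bigotimes_j L(x_j)$, where $L(x_j)$ is the irreducible algebraic representation of $\GL_{n,\bF}$ of highest weight~$x_j$, on which $\GL_n(\mbf)$ acts through~$\kappa_j$. The map $a \mapsto F_a$ is a bijection from Serre weights to irreducible $\bF$-representations of~$\GL_n(\mbf)$. For a Hodge type~$\lambda$, let $\Lbar_\lambda \in R(\GL_n(\mbf))$ be the class of the tensor product over~$\sigma$ of the dual Weyl modules of highest weight~$\lambda_\sigma$.

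\begin{lemma}\label{Weyl}
If $F_a$ occurs in~$\Lbar_\lambda$ then $a \preceq \lambda$. If $\lambda$ lifts~$a$, then $F_a$ occurs exactly once.
\end{lemma}
\begin{proof}
The class~$\Lbar_\lambda$ is a sum of classes~$F_x$ with $x_j \leq \lambda_j$, in which $x = (\lambda_j)_j$ appears once. By Lemma~\ref{height} it suffices to show that every constituent~$F_a$ of~$F_x$ has $a \preceq x$. We use induction on~$\hgt(x)$. If $x$ is not restricted, write $x_j = y_j + pb_{j-1}$ with $y$ restricted and $b \in X_+$ not central. Steinberg's tensor product theorem gives $F_x \cong F_y \otimes F_b$. The class of this representation is a sum of classes~$F_{x'}$ with $x'_j \leq y_j + b_j$, and these satisfy $x' \preceq x$ and $\hgt(x') < \hgt(x)$.
\end{proof}

\section{Integral $p$-adic Hodge theory.}\label{lattices}

\paragraph{\'Etale $\varphi$-modules.}
To a representation~$V$ of~$G_F$ over~$\bF$ we attach, following~\cite{Fon90}, an \'etale $\varphi$-module $D(V)$ over $\mbf((u)) \otimes_{\bF_p} \bF$, where $\varphi(u) = u^p$. It is a direct sum of $\bF((u))$-vector spaces~$D_j$, and $\varphi$ maps $D_{j-1}$ to~$D_j$. A \emph{lattice} is a sum $M = \bigoplus_j M_j$ of $\bF[[u]]$-lattices $M_j \subset D_j$, and $\varphi^*M$ is the lattice spanned by~$\varphi(M)$. We use two different versions of~$D(V)$, according to whether $F$ is ramified.

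If $e>1$, we fix a uniformizer~$\pi$ of~$F$ and a compatible system of $p$-power roots of~$\pi$. This defines an element~$u$ of the tilt~$C^\flat$ of a completed algebraic closure, and $D(V)$ is the module attached to the restriction of~$V$ to $F_\infty = F(\pi^{1/p^\infty})$. The field~$\mbf$ acts on~$D_j$ through~$\kappa_j$. The group~$G_F$ acts on $D(V) \otimes_{\mbf((u))} C^\flat = V \otimes_{\bF_p} C^\flat$, and the letter~$g$ will denote an arbitrary element of~$G_F$. We put $M^\flat = M \otimes_{\mbf[[u]]} \mO_{C^\flat}$. We normalize the valuation by $v(u) = 1$, and fix $z \in C^\flat$ of valuation
\begin{displaymath}
v_0 = 1 + \frac{e}{p-1}.
\end{displaymath}
The element $\theta_g = g(u)/u$ satisfies $v(\theta_g - 1) \geq ep/(p-1) = v_0 + e - 1$, with equality when $g$ moves~$\pi^{1/p}$.

If $e = 1$, so that $p$ is odd, we start from the cyclotomic $(\varphi, \Gamma)$-module of~$V$ over~$\mbf((X))$. We let $D(V)$ be its submodule of invariants under the torsion subgroup~$\Delta$ of~$\Gamma$, and $F_\infty$ the cyclotomic $\bZ_p$-extension. Here
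\begin{displaymath}
u = -p + \sum_{x \in \bF_p}(1+X)^{[x]},
\end{displaymath}
so that $\bZ_p[[X]]^\Delta = \bZ_p[[u]]$ and $u$ is a unit multiple of~$X^{p-1}$ modulo~$p$. We let $D_j$ be the summand on which $\mbf$ acts through~$\kappa_{j+1}$; this shift makes Theorem~\ref{KisinWach} uniform. The letter~$g$ will denote the single element $\gamma \in \Gamma$ with $\varepsilon(\gamma) = 1+p$, and we put $M^\flat = M$ and $z = u$. Since $\gamma(X) = X + X^p + X^{p+1}$ modulo~$p$, we have $\gamma(u) = u + \alpha u^2 + \cdots$ for some $\alpha \in \bF_p^\times$.

\begin{defn}
A lattice~$M$ is \emph{crystalline} if $(g-1)M \subset zM^\flat$ for all~$g$.
\end{defn}

This property is preserved by tensor products, by duals, and by multiplication by any power of~$u$. If $M$ is crystalline, the reduction of $z^{-1}(g-1)$ modulo the maximal ideal is a linear operator~$\Theta_g$ on~$M/uM$. For $e = 1$ we denote it by~$\Theta$, and we let $\mS_j \subset \mathrm{End}_{\bF}(M_j/uM_j)$ be the span of its $j$-th component. For $e>1$ the operators~$\Theta_g$ have coefficients in the residue field~$\overline{\mbf}$ of~$C^\flat$, and we let $\mS_j$ be the smallest $\bF$-subspace of $\mathrm{End}_{\bF}(M_j/uM_j)$ such that $\mS_j \otimes_{\mbf} \overline{\mbf}$ contains all their $j$-th components. We refer to the elements of~$\mS_j$ as \emph{Sen operators}.

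\begin{lemma}\label{stable}
If $M$ and~$M'$ are crystalline lattices in~$D(V)$, then the image of $M_j \cap M'_j$ in~$M_j/uM_j$ is stable under~$\mS_j$.
\end{lemma}
\begin{proof}
The operator $z^{-1}(g-1)$ maps $M \cap M'$ into $M^\flat \cap M'^\flat$, which equals $(M \cap M')^\flat$ by flatness.
\end{proof}

\paragraph{Lattices attached to crystalline representations.}
Let $\fS = W(\mbf)[[u]] \otimes_{\bZ_p} \mO = \prod_j \mO[[u]]$, with the Frobenius given by $\varphi(u) = u^p$ if $e>1$ and by $\varphi(1+X) = (1+X)^p$ if $e = 1$. Put $\pi_\sigma = \sigma(\pi)$ if $e>1$, and $\pi_\sigma = -p$ if $e=1$. Let $P = (\prod_{\sigma|j}(u - \pi_\sigma))_j \in \fS$.

\begin{thm}\label{KisinWach}
There is a tensor functor $T \mapsto \fM(T)$ from $\mO$-lattices in crystalline representations of~$G_F$ to finite free $\fS$-modules~$\fM$ with an isomorphism $\varphi^*\fM[1/P] \cong \fM[1/P]$. It has the following properties.
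\begin{enumerate}
\item $\fM(T)/\varpi$ is a crystalline lattice in~$D(T/\varpi)$.
\item The exponents of the elementary divisors of $\varphi^*\fM_{j-1}$ relative to~$\fM_j$ at $u = \pi_\sigma$, for $\sigma | j$, are the $\sigma$-labelled Hodge--Tate weights of~$T$.
\item The $\varphi$-module $(\fM(T)/u)[1/p]$ is isomorphic to $D_{\mathrm{cris}}(T[1/p])$.
\item If $T' \subset T$ is a saturated subrepresentation and $\fM(T)/\fM(T')$ is free, then this quotient is $\fM(T/T')$.
\end{enumerate}
\end{thm}
\begin{proof}
After a Tate twist we can assume that the Hodge--Tate weights are nonnegative. For $e>1$ we take the Breuil--Kisin module of~\cite{Kis06}, normalized as in \cite[Section~2.1]{Bar20}. Then (2) and~(3) are due to Kisin, and (1) is the theorem of Gee--Liu--Savitt~\cite{GLS14}, in the form given for all~$p$ in \cite[Theorem~2.1.12]{Bar20}.

For $e = 1$ we take the $\Delta$-invariants of the Wach module~$\mathbf{N}(T)$ of~\cite{Ber04}. They span~$\mathbf{N}(T)$, because $\Gamma$ acts trivially on $\mathbf{N}(T)/X$, and this also gives~(1). Properties (2) and~(3) are proved in \cite[Section~III]{Ber04}, since $u+p$ is a unit multiple of~$\varphi(X)/X$.

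Property~(4) follows from the uniqueness of a free lattice of finite height, respectively of a Wach module, inside the \'etale $\varphi$-module of~$T/T'$.
\end{proof}

Given two $\bF[[u]]$-lattices $L, L'$ in the same $n$-dimensional space, let $\inv(L,L') \in \bZ^n_+$ be the tuple~$(d_i)$ such that $L' = \bigoplus_i u^{d_i}\bF[[u]]m_i$ for some basis~$(m_i)$ of~$L$. Then $S_i(\inv(L,L'))$ is the largest integer~$d$ such that $\bigwedge^iL' \subset u^d\bigwedge^iL$. It follows that
\begin{equation}\label{triangle}
\inv(L,L'') \leq \inv(L,L') + \inv(L',L'').
\end{equation}
The \emph{type} of a lattice $M \subset D(V)$ is the element $\mu(M) \in X_+$ given by $\mu(M)_j = \inv(M_j, \varphi^*M_{j-1})$.

\begin{lemma}\label{Hodgebound}
If $T$ is crystalline of Hodge type~$\lambda$, then $\mu(\fM(T)/\varpi)_j \leq \lambda_j + e\eta$.
\end{lemma}
\begin{proof}
By Theorem~\ref{KisinWach}(2), each $i \times i$ minor of the matrix of $\varphi: \fM_{j-1} \to \fM_j[1/P]$ is the product of $\prod_{\sigma|j}(u - \pi_\sigma)^{S_i(\lambda_\sigma + \eta)}$ and an element of~$\mO[[u]]$. This element is a unit if $i = n$. Now reduce modulo~$\varpi$.
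\end{proof}

\paragraph{Ordinary and rigid lattices.}
Let $\nu \in X_+$ be such that each~$\nu_j$ has distinct entries, and list these in increasing order as $r_{j,1} < \cdots < r_{j,n}$. We say that $M \subset D(V)$ is \emph{ordinary of type~$\nu$} if it has a basis $m_1, \ldots, m_n$ with the following two properties. First, for each~$i$ the span of $m_1, \ldots, m_i$ is a lattice in~$D(V_i)$, for a subrepresentation $V_i \subset V$. Second, the matrix of $\varphi : D_{j-1} \to D_j$ is
\begin{displaymath}
\diag(u^{r_{j,1}}, \ldots, u^{r_{j,n}})\,B_j, \qquad B_j \in \GL_n(\bF[[u]]) \text{ upper triangular}.
\end{displaymath}
Then $\varphi^*M_{j-1}$ has basis $(u^{r_{j,i}}m_i)_i$, and $\mu(M) = \nu$. We call the basis \emph{adapted} if every $B_j(0)$ is diagonal. Adapted bases exist, because a constant upper unipotent change of basis of~$M_{j-1}$ multiplies $B_j(0)$ on the right and leaves the other constant terms alone.

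The \emph{Hodge flag} of $M_{j-1}/uM_{j-1}$ consists of the subspaces~$H^i_{j-1}$ spanned by $m_{i+1}, \ldots, m_n$ in an adapted basis. It is independent of this basis, since $\varphi$ identifies $H^i_{j-1}$ with the image of $\varphi^*M_{j-1} \cap u^{r_{j,i+1}}M_j$ in $\varphi^*M_{j-1}/u$.

\begin{defn}
A lattice~$M$ is \emph{rigid of type~$\nu$} if it is crystalline and ordinary of type~$\nu$, and if for each~$j$ there exists $\Theta_j \in \mS_j$ such that every $\Theta_j$-stable subspace $W \subset (M_j/uM_j) \otimes \overline{\bF}$ intersects $H_j^{\dim W} \otimes \overline{\bF}$ trivially.
\end{defn}

\begin{pp}\label{inequality}
Let $M \subset D(V)$ be rigid of type~$\nu$, let $M' \subset D(V)$ be a crystalline lattice, and put $b_j = \inv(M_j, M'_j)$. Then
\begin{displaymath}
\nu_j + p\,b_{j-1} \leq \mu(M')_j + b_j \quad \text{for all } j.
\end{displaymath}
In particular, if $\mu(M')_j \leq \nu_j$ for all~$j$ then $M' = M$.
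\end{pp}
\begin{proof}
Let $d_1 \leq \cdots \leq d_n$ be the entries of~$b_{j-1}$. For $d \in \bZ$, the image of $M_{j-1} \cap u^{-d}M'_{j-1}$ in $M_{j-1}/u$ has dimension $\#\{i : d_i \leq d\}$, and it is stable under~$\Theta_{j-1}$ by Lemma~\ref{stable}. The operator $\Theta_{j-1}$ is upper triangular, so its eigenvalues lie in~$\bF$, and we can refine this filtration to a complete stable flag. We obtain elements
\begin{displaymath}
w_i \in M_{j-1} \cap u^{-d_i}M'_{j-1}
\end{displaymath}
such that $w_1, \ldots, w_i$ span an $i$-dimensional stable subspace modulo~$u$, for every~$i$. By rigidity this subspace is a complement to~$H^i_{j-1}$. Therefore the coefficient of $m_1 \wedge \cdots \wedge m_i$ in
\begin{displaymath}
\varphi(u^{d_1}w_1) \wedge \cdots \wedge \varphi(u^{d_i}w_i) \in {\textstyle\bigwedge^i} \varphi^*M'_{j-1}
\end{displaymath}
has valuation exactly $S_i(\nu_j) + pS_i(b_{j-1})$. It follows that $S_i(\inv(M_j, \varphi^*M'_{j-1})) \leq S_i(\nu_j + pb_{j-1})$, and equality holds for $i = n$ by comparing determinants. Together with~(\ref{triangle}), this gives
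\begin{displaymath}
\nu_j + pb_{j-1} \leq \inv(M_j, \varphi^*M'_{j-1}) \leq b_j + \mu(M')_j.
\end{displaymath}
The last claim follows from Lemma~\ref{height}.
\end{proof}

Crystalline lattices of rank one are rigid, so they are determined by their type.

\section{Ordinary deformations.}\label{ordinary}

Let $\lambda$ be a Hodge type. Choose crystalline characters $\delta_1, \ldots, \delta_n : G_F \to \mO^\times$ such that the $\sigma$-labelled weight of~$\delta_i$ is the $i$-th smallest entry of $\lambda_\sigma + \eta$. A representation over an $\mO$-algebra is \emph{ordinary} if it has a stable flag of direct summands whose $i$-th graded piece is an unramified twist of~$\delta_i$, the first piece being the subrepresentation.

\begin{lemma}\label{ordinarylattice}
Let $T$ be crystalline of Hodge type~$\lambda$. Then $T$ is ordinary if and only if $M = \fM(T)/\varpi$ is ordinary of type $(\lambda_j + e\eta)_j$.
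\end{lemma}
\begin{proof}
We use induction on~$n$. After twisting by~$\delta_1^{-1}$, the smallest weight at each~$\sigma$ is zero, and $\varphi$ preserves~$\fM(T)$.

Suppose that $T_1 \subset T$ is a saturated unramified line, and let $L = \fM(T_1)/\varpi \subset M$. Then $\varphi^*L = L$. If $L_j \subset uM_j$ for some~$j$, then $L_{j+s} \subset u^{p^s}M_{j+s}$ for all $s \geq 0$, which is absurd. So $\fM(T_1)$ is a direct summand of~$\fM(T)$, and $M/L = \fM(T/T_1)/\varpi$ by Theorem~\ref{KisinWach}(4).

If $T$ is ordinary then such a line exists, and $M/L$ is ordinary by induction. The first row of the Frobenius matrix of~$M$ is integral, with a unit on the diagonal. Hence $M$ is ordinary.

Conversely, if $M$ is ordinary then $\varphi$ is not nilpotent on~$M/uM$, so $D_{\mathrm{cris}}(T[1/p])$ has a nonzero part of slope zero. By weak admissibility all the Hodge--Tate weights of this part are zero. So it is weakly admissible, and of rank one since the weights are regular. It therefore defines an unramified line~$T_1$. Since $\varphi$ is topologically nilpotent on the quotient of~$M$ by~$m_1$, the lattice~$L$ is spanned by~$m_1$. Then $M/L$ is ordinary, and so is $T/T_1$ by induction.
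\end{proof}

From now on $\lambda$ lifts a Serre weight, with representative $a = (\lambda_j)_j$. We put $\nu_j = a_j + e\eta$, with entries $r_{j,1} < \cdots < r_{j,n}$. Then
\begin{displaymath}
e \leq r_{j,i+1} - r_{j,i} \leq p+e-1.
\end{displaymath}
We call the index~$i$ \emph{Steinberg} if the upper bound is attained for all~$j$. The restriction to inertia of the reduction~$\overline{\delta}_i$ depends only on the Serre weight, and $\overline{\delta}_i/\overline{\delta}_{i+1}$ agrees with~$\omega$ on inertia if $i$ is Steinberg.

\begin{defn}
A representation $\rhobar : G_F \to \GL_n(\bF)$ is \emph{nonsplit of weight~$a$} if it is upper triangular, its diagonal characters~$\chi_i$ are unramified twists of the~$\overline{\delta}_i$, and the classes $c_i \in H^1(\chi_i/\chi_{i+1})$ of its two-dimensional subquotients satisfy the following conditions.
\begin{enumerate}
\item If $i$ is not Steinberg, then $\chi_i/\chi_{i+1} \notin \{1, \omega\}$ and $c_i \neq 0$.
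\item If $i$ is Steinberg, then $\chi_i/\chi_{i+1} = \omega$ and $c_i$ is tr\`es ramifi\'e.
\end{enumerate}
\end{defn}

Such a representation has a unique stable flag. The definition describes a general point of~$\mC_a$, by the construction of this component in \cite[Section~5.5]{EG23}. The next proposition is a variant of familiar calculations with ordinary deformations: compare \cite[Section~2.4]{CHT08} and \cite[Section~5.5]{EG23}.

\begin{pp}\label{smooth}
Let $\rhobar$ be nonsplit of weight~$a$. The ordinary lifts of~$\rhobar$ are classified by a quotient~$R^{\mathrm{ord}}$ of~$R^\square_{\rhobar}$. It is formally smooth over~$\mO$, and its points in characteristic zero are crystalline of Hodge type~$\lambda$.
\end{pp}
\begin{proof}
Let $R^{\mathrm{ord}}$ represent the functor of ordinary lifts together with their flag. To see that $R^\square_{\rhobar} \to R^{\mathrm{ord}}$ is surjective, we check that the trivial lift to $\bF[\epsilon]$ has only one flag as in the definition. Its first step is given by an equivariant map $\chi_1 \to \rhobar/\chi_1$. If this map is not zero then $\chi_1 = \chi_2$, so the index~$1$ is Steinberg and $\omega = 1$. The character of the line is then $\chi_1(1 + \epsilon c)$ for a nonzero multiple~$c$ of~$c_1$. But $c_1$ is ramified, because unramified classes are peu ramifi\'e. So the map is zero, and we conclude by induction on~$n$.

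For smoothness it is enough to consider upper triangular lifts. Let $\ft$ and~$\fn$ be the diagonal and the strictly upper triangular matrices. Along a small surjection the diagonal characters can always be lifted, and the remaining obstruction lies in~$H^2(\fn)$. Changing the lifts of the characters changes the obstruction by an arbitrary element in the image of the connecting map $H^1_{\mathrm{ur}}(\ft) \to H^2(\fn)$. So we have to prove that this map is surjective.

Let $\fn_k \subset \fn$ be the span of the entries $(i,i')$ with $i' - i \geq k$. For $k \geq 2$, the connecting map $H^1(\fn_{k-1}/\fn_k) \to H^2(\fn_k/\fn_{k+1})$ has the form
\begin{displaymath}
(y_i)_i \mapsto (\pm\, c_i \cup y_{i+1} \pm y_i \cup c_{i+k-1})_i.
\end{displaymath}
Cup product with $c_i \neq 0$ is surjective onto $H^2(\chi_i/\chi_{i+k})$, by Tate duality. Solving successively for $y_2, y_3, \ldots$ we see that the connecting map is surjective. Hence $H^2(\fn) = H^2(\fn/\fn_2) = \bigoplus_i H^2(\chi_i/\chi_{i+1})$, where only the Steinberg indices contribute. The map from $H^1_{\mathrm{ur}}(\ft)$ is $(x_i)_i \mapsto (\pm(x_i - x_{i+1}) \cup c_i)_i$. It is surjective because the relevant~$c_i$ are tr\`es ramifi\'e.

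Finally, let $T$ be an ordinary lift in characteristic zero, with first step~$T_1$. By induction $T/T_1$ is crystalline, so $U = \Hom(T/T_1, T_1)[1/p]$ is crystalline with negative Hodge--Tate weights. By~\cite{BK90} and the Euler characteristic formula, $H^1_f(U)$ has codimension~$h^2(U)$ in~$H^1(U)$. If $h^2(U) \neq 0$ then $\varepsilon$ is a constituent of~$U$. By comparing weights, it is the ratio of the first two characters and $r_{j,2} - r_{j,1} = e$ for all~$j$. Then the index~$1$ is not Steinberg although $\chi_1/\chi_2 = \omega$, which is a contradiction.
\end{proof}

By Proposition~\ref{smooth} and Lemma~\ref{ordinarylattice}, if $\rhobar$ is nonsplit of weight~$a$ then $D(\rhobar)$ contains a crystalline ordinary lattice of type~$\nu$.

We will build these representations one character at a time. Let $a'$ be the Serre weight of~$\GL_{n-1}$ whose exponents are $r_{j,2}, \ldots, r_{j,n}$. We number the characters of a nonsplit representation of weight~$a'$ as $\chi_2, \ldots, \chi_n$.

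\begin{lemma}\label{Steinbergextension}
Suppose that the index~$1$ is Steinberg, and let $\rhobar'$ be nonsplit of weight~$a'$. Then some extension of~$\rhobar'$ by $\chi_1 = \omega\chi_2$ is nonsplit of weight~$a$.
\end{lemma}
\begin{proof}
The obstruction to lifting $c_1 \in H^1(\omega)$ to $H^1(\Hom(\rhobar', \chi_1))$ lies in a group dual to $\Hom_{G_F}(\chi_2, \rhobar'/\chi_2)$. This group is zero unless $n \geq 3$ and $\chi_2 = \chi_3$. In that case $\omega = 1$, the class~$c_2$ is tr\`es ramifi\'e, and the obstruction is $\pm c_1 \cup c_2$. Since $c_2$ is ramified, the hyperplane orthogonal to it is not the peu ramifi\'e one. So it contains a tr\`es ramifi\'e class.
\end{proof}

\section{Construction of rigid lattices.}\label{rigid}

The goal of this section is the following result.

\begin{thm}\label{existence}
For every Serre weight~$a$ there exists, after enlarging~$\bF$, a representation~$\rhobar_a$ that is nonsplit of weight~$a$ and such that $D(\rhobar_a)$ contains a rigid lattice of type $\nu = (a_j + e\eta)_j$.
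\end{thm}

\paragraph{Extensions of lattices.}
Let $L \subset D(\chi_1)$ and $M' \subset D(\rhobar')$ be crystalline ordinary lattices of ranks $1$ and~$n-1$, with exponents $r_{j,1}$ and $r_{j,2}, \ldots, r_{j,n}$ respectively. Put
\begin{displaymath}
N = \Hom(M', L), \qquad h_j = r_{j,2} - r_{j,1} \in [e, p+e-1].
\end{displaymath}
An extension~$\rhobar$ of~$\rhobar'$ by~$\chi_1$, together with a linear splitting $\iota : D(\rhobar') \to D(\rhobar)$, gives a \emph{pair} $(x, \xi)$. Here $x = (\varphi - 1)\iota$ and $\xi_g = (g-1)\iota$, so that
\begin{equation}\label{cocycle}
(\varphi - 1)\xi_g = (g-1)x.
\end{equation}
The pairs form an $\bF$-vector space under Baer sum, and the class of the extension is a linear function of the pair. Replacing $\iota$ by $\iota + w$ adds $((\varphi - 1)w, (g-1)w)$ to the pair.

The crystalline ordinary lattices with sublattice~$L$ and quotient~$M'$ are the lattices $L \oplus \iota(M')$ for which $x \in \varphi^*N$ and $\xi_g \in zN^\flat$ for all~$g$. We call such pairs \emph{integral}. For an integral pair, the part of the first row of~$\Theta_g$ that lies off the diagonal is the reduction of~$z^{-1}\xi_g$. We say that $\xi$ is \emph{negligible at~$j$} if the $j$-th component of this reduction is zero for all~$g$.

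Suppose for the moment that $n = 2$, and put $\chi = \chi_1/\chi_2$. Then $\varphi^*N_{j-1} = u^{-h_j}N_j$, so $\varphi - 1$ maps $uN$ into~$u^{1-e}N$. It is bijective on~$u^BN$ for large~$B$. Its kernel on $N[1/u]$ has dimension~$h^0(\chi)$, because $F_\infty/F$ is totally wildly ramified. Hence
\begin{equation}\label{dimQ}
Q = u^{1-e}N/(\varphi - 1)(uN) \quad \text{has dimension at most} \quad ef + h^0(\chi).
\end{equation}

\begin{lemma}\label{peuramifie}
Suppose that $n = 2$, that the index~$1$ is Steinberg, and that $\chi = \omega$. If an integral pair has $x \in u^{1-e}N$, and $\xi$ is negligible at every~$j$, then its class is peu ramifi\'e.
\end{lemma}
\begin{proof}
The classes of these pairs form a subspace $H \subset H^1(\omega)$. The operator~$\varphi$ strictly increases the valuation of a nonzero negligible~$\xi_g$. Indeed, if $e>1$ then $h_j = (p-1)v_0$, and if $e=1$ then $\xi \in u^2N$ and $h_j = p$. So $\xi$ is determined by~$x$ through~(\ref{cocycle}). Changing $\iota$ by an element of~$uN$ preserves our conditions, so the class is zero whenever $x$ maps to zero in~$Q$. By~(\ref{dimQ}) we have $\dim H \leq ef + h^0(\omega)$, which is the dimension of the peu ramifi\'e hyperplane.

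It remains to see that $H$ contains this hyperplane. A peu ramifi\'e class lifts to a crystalline extension of~$\mO$ by~$\mO(1)$. By Lemma~\ref{ordinarylattice}, it is represented by a pair that is integral for the lattice in~$D(\omega)$ with all $h_j = e$, and that lattice is~$uN$. This pair has $x \in u^{1-e}N$ and $\xi_g \in uzN^\flat$, as required.
\end{proof}

\paragraph{The ramified case.}

\begin{lemma}\label{ramifiedranktwo}
Assume that $e>1$. Then the Sen operators of a crystalline lattice of rank one are zero. Furthermore, let $n = 2$, fix~$j_0$, and let $H_{j_0} \subset H^1(\chi)$ be the space of classes of integral pairs that are negligible at~$j_0$.
\begin{enumerate}
\item If the index~$1$ is not Steinberg, then $H_{j_0} \neq H^1(\chi)$.
\item If it is Steinberg and $\chi = \omega$, then $H_{j_0}$ consists of peu ramifi\'e classes.
\end{enumerate}
\end{lemma}
\begin{proof}
A crystalline lattice~$N$ of rank one has a basis with $\varphi(y_{j-1}) = t_ju^{-h_j}y_j$, for some $t_j \in \bF^\times$ and $h_j \in \bZ$. Let $\beta_j \in \bZ_{(p)}$ be the solution of $\beta_j = p\beta_{j-1} - h_j$. Then
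\begin{displaymath}
g(y_j) = \theta_g^{-\beta_j}y_j.
\end{displaymath}
Indeed, both sides are compatible with~$\varphi$, so their ratio is a $\varphi$-invariant unit congruent to~$1$. Since $v(\theta_g - 1) > v_0$, the Sen operators vanish.

Now let $(x,\xi)$ be an integral pair, and measure valuations with respect to the~$y_j$. We have $(g-1)(u^ly_j) = (\theta_g^{l - \beta_j} - 1)u^ly_j$, and $l - \beta_j \equiv l + h_j$ modulo~$p$. There are two cases.
\begin{itemize}
\item If $p \nmid l + h_j$, the valuation is at least $l + v_0 + e - 1$, with equality when $g$ moves~$\pi^{1/p}$.
\item If $p \mid l + h_j$ and $l \geq -h_j$, the valuation is at least $-h_j + p(v_0 + e-1)$. This is greater than~$v_0$, because $h_j \leq (p-1)v_0$.
\end{itemize}
The same bound on~$h_j$ shows that $\varphi$ preserves~$zN^\flat$, so $(g-1)x \in zN^\flat$ by~(\ref{cocycle}). Hence the only monomials~$u^ly_j$ with $l < 1-e$ that can appear in~$x$ have $p \mid l + h_j$. This forces $l = -h_j$, since $p - h_j \geq 1-e$. We remove these monomials by changing~$\iota$ by a constant combination of the~$y_j$, which does not change the Sen operators. So we can assume that $x \in u^{1-e}N$.

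Consider the equation $\xi_{g,j} = \varphi(\xi_{g,j-1}) - (g-1)x_j$. If $h_j = p+e-1$, the last term has valuation greater than~$v_0$, and $\xi$ is negligible at~$j$ if and only if it is negligible at~$j-1$. Together with Lemma~\ref{peuramifie}, this proves~(2).

For~(1), the same remark allows us to assume that $h_{j_0} < p+e-1$. Then $\varphi(\xi_{g,j_0-1})$ has valuation greater than~$v_0$, and $p \nmid 1 - e + h_{j_0}$. If $\xi$ is negligible at~$j_0$, it follows that the coefficient of $u^{1-e}y_{j_0}$ in~$x$ is zero. This coefficient defines a nonzero linear form on~$Q$. On the other hand, $\varphi$ is now topologically nilpotent on~$zN^\flat$, so $\xi$ is determined by~$x$, and the class vanishes when $x$ maps to zero in~$Q$. By~(\ref{dimQ}) we find $\dim H_{j_0} < ef + h^0(\chi) \leq h^1(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence} when $e>1$]
We construct by induction on~$n$ a representation that is nonsplit of weight~$a$, and such that $c_i$ lies in none of the subspaces~$H_j$ of Lemma~\ref{ramifiedranktwo} whenever $i$ is not Steinberg. Suppose that $\rhobar'$ has been constructed. If the index~$1$ is Steinberg we apply Lemma~\ref{Steinbergextension}. Otherwise we choose the unramified twist~$\chi_1$ so that no $\chi_1/\chi_i$ with $i>1$ equals $1$ or~$\omega$. Then every class in $H^1(\chi_1/\chi_2)$ lifts to $H^1(\Hom(\rhobar', \chi_1))$, and for large~$\bF$ we can avoid $f$ proper subspaces.

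Let $\rhobar_a$ be the result, and let $M \subset D(\rhobar_a)$ be a crystalline ordinary lattice of type~$\nu$. Apply Lemma~\ref{ramifiedranktwo} to the subquotients of~$M$ of ranks one and two. We find that $\mS_j$ consists of strictly upper triangular matrices, and that none of the entries $(i,i+1)$ vanishes identically on~$\mS_j$. For large~$\bF$, some $\Theta_j \in \mS_j$ has all these entries nonzero. It is then regular nilpotent, and its only stable subspaces are the spans of $m_1, \ldots, m_i$. These are complementary to the~$H^i_j$.
\end{proof}

\paragraph{The operator~$\psi$.}
For the rest of the section $e = 1$, and we write $\xi$ for~$\xi_\gamma$. By~\cite{Her98}, every solution of~(\ref{cocycle}) in~$N[1/u]$ comes from an extension.

Let $\psi$ be the usual left inverse of~$\varphi$. It commutes with~$\Gamma$ and satisfies $\psi(c\,\varphi(w)) = \psi(c)w$ for scalars~$c$. We have $\psi(X^l\bF[[X]]) = X^{\lfloor l/p \rfloor}\bF[[X]]$, and taking $\Delta$-invariants gives
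\begin{equation}\label{psi}
\psi(u^l\bF[[u]]) = u^k\bF[[u]] \quad \text{for } pk + 2 - p \leq l \leq pk+1.
\end{equation}
In particular $\psi(u^{pk+1})$ has valuation exactly~$k$. Since $uN \subset u^2\varphi^*N$, we also see that $\psi$ preserves~$uN$. The next lemma is an integral form of the bijectivity of $\gamma - 1$ on the kernel of~$\psi$ \cite{Her98, CC99}.

\begin{lemma}\label{solve}
Let $y \in u^2\varphi^*N$ satisfy $\psi(y) = 0$. Then $y = (\gamma - 1)x$ for some $x \in \varphi^*N$. If $y \in u^3\varphi^*N$, we can take $x \in u\varphi^*N$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the kernel of~$\psi$ on~$\varphi^*N$, and put $\widetilde{N} = N \otimes_{\bF[[u]]} \bF[[X]]$. The kernel of~$\psi$ on $\varphi^*\widetilde{N}$ is $\bigoplus_{i=1}^{p-1}(1+X)^i\varphi(\widetilde{N})$, and $\Delta$ permutes the summands simply transitively. So $\Lambda \cong (1+X)\varphi(\widetilde{N}) \cong \widetilde{N}$, and under this identification $\gamma - 1$ becomes $w \mapsto X\gamma(w) + (\gamma - 1)w$. As $p>2$, this map is multiplication by~$X$ on the $X$-adic graded module. Hence $(\gamma - 1)\Lambda$ has codimension $\dim(N/uN)$ in~$\Lambda$.

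If $x \equiv \varphi(w_0) + u\varphi(w_1)$ modulo $u^2\varphi^*N$, with $w_0, w_1 \in N$, then
\begin{equation}\label{firstorder}
(\gamma - 1)x \equiv \alpha u^2\varphi(w_1) \bmod u^3\varphi^*N, \qquad \psi(x) \equiv w_0 + \psi(u)w_1 \bmod uN.
\end{equation}
So $(\gamma-1)\Lambda \subset \Lambda \cap u^2\varphi^*N$. The elements $u\varphi(w) - \varphi(\psi(u)w)$ of~$\Lambda$ show that $\Lambda \cap u^2\varphi^*N$ has codimension at least $\dim(N/uN)$, so the inclusion is an equality. Finally, if $x \in \Lambda$ and $(\gamma - 1)x \in u^3\varphi^*N$, then~(\ref{firstorder}) gives $w_1 \in uN$ and then $w_0 \in uN$.
\end{proof}

Fix an adapted basis $m_2, \ldots, m_n$ of~$M'$ and a basis of~$L$, and let $y_2, \ldots, y_n$ be the dual basis of~$N$. In~$N_j$, the elements $y_3, \ldots, y_n$ lie in $u^{h_j+1}\varphi^*N_{j-1}$, and modulo this lattice $y_2$ is a nonzero multiple of $u^{h_j}\varphi(y_2)$. By~(\ref{psi}), for $k' = pk + 1 - h_j$ the operator~$\psi$ therefore induces a map
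\begin{equation}\label{leading}
u^{k'}N_j/u^{k'+1}N_j \to u^kN_{j-1}/u^{k+1}N_{j-1}
\end{equation}
that kills $u^{k'}y_3, \ldots, u^{k'}y_n$ and sends $u^{k'}y_2$ to a nonzero multiple of~$u^ky_2$. We call an element of~$N_j$ \emph{pure of order~$k$} if it lies in $u^k(\bF^\times y_2 + uN_j)$. Thus $\psi$ takes pure elements of order~$k'$ to pure elements of order~$k$.

An integral pair gives an adapted basis of $L \oplus \iota(M')$ precisely when $x \in u\varphi^*N$, and this can always be arranged by changing~$\iota$ by an element of~$N$. When it holds we call $u^{-1}\xi \in N/uN$ the \emph{row} of the lattice.

\begin{lemma}\label{unramifiedSteinberg}
Suppose that the index~$1$ is Steinberg, that $\chi_1/\chi_2 = \omega$, and that $(x,\xi)$ is an integral pair with $x \in u\varphi^*N$ whose class~$c_1$ is tr\`es ramifi\'e. Then each component of the row is a nonzero multiple of~$y_2$.
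\end{lemma}
\begin{proof}
Here $h_j = p$, so $(\gamma - 1)x = (\varphi - 1)\xi \in u^3\varphi^*N$. By~(\ref{firstorder}) we get $x \in u^2\varphi^*N$, and so $\psi(x) \in uN$. Applying~$\psi$ to~(\ref{cocycle}) gives $\xi - \psi(\xi) = (\gamma - 1)\psi(x) \in u^2N$. By~(\ref{leading}) with $k = k' = 1$, the components of the row are multiples of~$y_2$, and they are all zero or all nonzero.

Suppose that they are all zero. Passing to the subrepresentation of dimension two, we can assume that $n = 2$. Then $\xi \in u^2N$, so that $(\gamma - 1)x \in u^2N = u^{p+2}\varphi^*N$. If a component of~$x$ had valuation $l \in [1,p-1]$ with respect to~$\varphi^*N$, then the same component of $(\gamma - 1)x$ would have valuation $l+1 \leq p$. So $x \in u^p\varphi^*N = N$, and $c_1$ is peu ramifi\'e by Lemma~\ref{peuramifie}. This is a contradiction.
\end{proof}

When the index~$1$ is not Steinberg, we only prove that the row can be made to approach~$y_2$. For $t \in \overline{\bF}{}^\times$, let $L(t)$ be the lattice obtained from~$L$ by extending scalars and replacing $\varphi$ by~$t\varphi$. It corresponds to an unramified twist~$\chi_1(t)$ of~$\chi_1$, and $t \mapsto \chi_1(t)$ has finite fibres.

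\begin{lemma}\label{limit}
Suppose that the index~$1$ is not Steinberg, and let $U$ be a Zariski open neighbourhood of $([y_2])_j$ in $\prod_j \mathbf{P}(N_j/uN_j)$. For all but finitely many~$t$, there is a crystalline ordinary extension of~$M'$ by~$L(t)$ whose row defines a point of~$U$, and whose class~$c_1$ is not zero.
\end{lemma}
\begin{proof}
We look for $x \in \varphi^*N$ and $\xi \in uN$ such that $(t\varphi - 1)\xi = (\gamma - 1)x$. Define $\overline{x} \in N/uN$ by $x \equiv \varphi(\overline{x})$ modulo~$u\varphi^*N$. Subtracting a lift of $t^{-1}\overline{x}$ from~$\iota$ makes the basis adapted, so the row is
\begin{equation}\label{row}
u^{-1}\xi - t^{-1}\Theta_N(\overline{x}),
\end{equation}
where $\Theta_N$ is the Sen operator of~$N$.

We first construct a formal solution near $t = \infty$. Fix~$j$, and put $k_0 = 1$ and $k_s = pk_{s-1} + 1 - h_{j+s}$. Then
\begin{displaymath}
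k_s - 1 = p(k_{s-1} - 1) + (p - h_{j+s}).
\end{displaymath}
So $k_s \geq 1$, and $k_s \to \infty$ because the index is not Steinberg. The pure elements of order~$k_s$ in~$N_{j+s}$ form a nonempty compact set, and these sets form an inverse system under~$\psi$. Choose an element of the inverse limit, extend it to $s<0$ by applying~$\psi$, and add up the resulting sequences over all~$j$. We obtain elements $\xi_s \in uN$, for $s \in \bZ$, with $\psi(\xi_s) = \xi_{s-1}$ and with the following properties.
\begin{itemize}
\item Each component of~$\xi_0$ is pure of order~$1$.
\item For $s \geq 1$, each component of~$\xi_s$ is pure and $\xi_s \in u^{p+1}\varphi^*N$.
\item $\xi_s \to 0$ as $s \to +\infty$.
\end{itemize}
The element $\varphi(\xi_{s-1}) - \xi_s$ is killed by~$\psi$. It lies in $u^2\varphi^*N$, and in $u^3\varphi^*N$ if $s \geq 1$. By Lemma~\ref{solve} it equals $(\gamma - 1)x_s$ for some $x_s \in \varphi^*N$, with $\overline{x}_s = 0$ for $s \geq 1$.

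Choose $B \geq 2$ such that $\varphi(u^BN) \subset u^{B+1}N$, and consider the map of finite-dimensional spaces
\begin{displaymath}
\Phi_t : (\varphi^*N/u^BN) \oplus (uN/u^BN) \to \varphi^*N/u^BN, \qquad (x,\xi) \mapsto (t\varphi - 1)\xi - (\gamma - 1)x.
\end{displaymath}
For $t \in \overline{\bF}{}^\times$ the operator $t\varphi - 1$ is bijective on~$u^BN$. So every element of $\ker \Phi_t$ lifts to an exact solution, with the same value of~(\ref{row}).

Now regard $t$ as a variable. For large~$s_0$ the element
\begin{displaymath}
\Big(\sum_{s \leq s_0} t^sx_s, \ \sum_{s \leq s_0}t^s\xi_s\Big)
\end{displaymath}
lies in the kernel of~$\Phi_t$ over $\bF((t^{-1}))$, since its image is $t^{s_0+1}\varphi(\xi_{s_0})$. The $j$-th component of its row~(\ref{row}) has the form $P_j(t)y_2 + O(t^{-1})$, where $P_j$ is a polynomial with nonzero constant term. The kernel of~$\Phi_t$ over~$\bF(t)$ is dense in its kernel over~$\bF((t^{-1}))$, so it contains an element whose row has the same form. This row defines a rational map from the $t$-line to $\prod_j\mathbf{P}(N_j/uN_j)$, with value $([y_2])_j$ at infinity. For all but finitely many $t \in \overline{\bF}{}^\times$ we can specialize, and we obtain a row that lies in~$U$ and has all its $y_2$-coordinates nonzero.

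It remains to check that $c_1 \neq 0$. For this we can assume that $n = 2$ and $x \in u\varphi^*N$. If the extension splits, then $x = (t\varphi - 1)w$ and $\xi = (\gamma - 1)w$ for some $w \in N[1/u]$. Since the row is not zero, $w \notin uN$. Let $l \leq 0$ be the smallest valuation of a component of~$w$, attained at~$j-1$. Then $x_j$ has valuation $pl - h_j \leq -h_j$, which contradicts $x \in u\varphi^*N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence} when $e=1$]
Call an upper triangular matrix \emph{bidiagonal} if its entries $(i,i+1)$ are all nonzero and the entries above them are zero. Call a set of $f$-tuples of upper triangular matrices \emph{large} if it is Zariski open, is stable under conjugation by tuples of diagonal matrices, and contains all tuples of bidiagonal matrices.

Let $\Omega_n$ be the set of tuples~$(\Theta_j)$ such that every $\Theta_j$-stable subspace~$W$ of dimension~$i$ meets the span of $m_{i+1}, \ldots, m_n$ trivially. We claim that $\Omega_n$ is large. It is stable under diagonal conjugation, and it is open because Grassmannians are proper. Suppose that $\Theta_j$ is bidiagonal, and let $w \in W$ be a nonzero vector whose first nonzero coordinate is in position~$l$. The first nonzero coordinates of $w, \Theta_jw, \ldots, \Theta_j^{l-1}w$ are in positions $l, l-1, \ldots, 1$, so these vectors are independent and $l \leq i$. This proves the claim.

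We prove the following statement by induction on~$n$: for every large~$\Omega$, there are a representation that is nonsplit of weight~$a$ and a crystalline ordinary lattice of type~$\nu$ in its $\varphi$-module, whose Sen operator lies in~$\Omega$ when written in an adapted basis. The theorem is the case $\Omega = \Omega_n$. For $n = 1$ we take $\fM(\delta_1)/\varpi$.

In general, let $L = \fM(\delta_1)/\varpi$, and let $(d_j)_j$ be its Sen operator, which is also that of every~$L(t)$. Let $\Omega'$ be the set of $(\Theta'_j)_j \in \Omega_{n-1}$ such that
\begin{displaymath}
\begin{pmatrix} d_j & y_2 \\ 0 & \Theta'_j \end{pmatrix}_j \in \Omega,
\end{displaymath}
where $y_2$ stands for the row vector $(1, 0, \ldots, 0)$. Then $\Omega'$ is large, so by induction we obtain a representation~$\rhobar'$ that is nonsplit of weight~$a'$, and a lattice~$M'$ with Sen operator in~$\Omega'$. In particular $M'$ is rigid. The rows that complete the Sen operator of~$M'$ to an element of~$\Omega$ define an open neighbourhood~$U$ of~$([y_2])_j$.

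If the index~$1$ is not Steinberg, we apply Lemma~\ref{limit} with a value of~$t$ such that $\chi_1(t)/\chi_2 \notin \{1,\omega\}$. If it is Steinberg, we take the extension~$\rhobar$ of Lemma~\ref{Steinbergextension} and a crystalline ordinary lattice of type~$\nu$ in~$D(\rhobar)$. The image of this lattice in~$D(\rhobar')$ is~$M'$, by Proposition~\ref{inequality}, and its row lies in~$U$ by Lemma~\ref{unramifiedSteinberg}.
\end{proof}

\section{Breuil--M\'ezard cycles.}\label{cycles}

For each Serre weight~$a$, fix a representation~$\rhobar_a$ as in Theorem~\ref{existence}.

\begin{thm}\label{minimalweight}
Let $\lambda$ be a Hodge type.
\begin{enumerate}
\item If $R^\lambda_{\rhobar_a} \neq 0$, then $a \preceq \lambda$.
\item If $\lambda$ lifts~$a$, then $R^\lambda_{\rhobar_a} = R^{\mathrm{ord}}$, and this is a power series ring over~$\mO$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $M$ be the rigid lattice in~$D(\rhobar_a)$; it remains rigid after enlarging~$E$. Let $T$ be a crystalline lift of Hodge type~$\lambda$, and put $M' = \fM(T)/\varpi$. By Proposition~\ref{inequality} and Lemma~\ref{Hodgebound},
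\begin{displaymath}
a_j + e\eta + p\,b_{j-1} \leq \mu(M')_j + b_j \leq \lambda_j + e\eta + b_j.
\end{displaymath}
This proves~(1).

For~(2), note that multiplying the~$M_j$ by powers of~$u$ preserves rigidity, since it changes the Sen operators by scalars. It replaces the representative of~$a$ by an arbitrary equivalent one, so we can assume that $\lambda_j = a_j$. Then $M' = M$ by Proposition~\ref{inequality}, and $T$ is ordinary by Lemma~\ref{ordinarylattice}. By Proposition~\ref{smooth}, the rings $R^\lambda_{\rhobar_a}$ and~$R^{\mathrm{ord}}$ are reduced $\mO$-flat quotients of $R^\square_{\rhobar_a}$ with the same points in characteristic zero. Hence they are equal.
\end{proof}

\paragraph{Cycles on the Emerton--Gee stack.}
We use the following results of \cite[Sections 4.8, 5.5 and~6.5]{EG23}. The reduced substack of~$\mX_n$ is equidimensional, and its irreducible components are the~$\mC_a$. For each Hodge type~$\lambda$ there is a closed substack $\mX^\lambda \subset \mX_n$ whose versal ring at~$\rhobar$ is~$R^\lambda_{\rhobar}$. Its special fibre~$\overline{\mX}{}^\lambda$ is supported on a union of components~$\mC_a$, and $Z(\lambda)$ is the associated cycle. Finally, a general point of~$\mC_a$ is nonsplit of weight~$a$. By Proposition~\ref{smooth}, it follows that $\mC_a \subset \overline{\mX}{}^\lambda$ whenever $\lambda$ lifts~$a$.

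\begin{thm}\label{basis}
If $\mC_a$ occurs in~$Z(\lambda)$ then $a \preceq \lambda$, and if $\lambda$ lifts~$a$ then $\mC_a$ has multiplicity one in~$Z(\lambda)$. For any choice of lifts~$\lambda(a)$ of the Serre weights, the cycles $Z(\lambda(a))$ are a basis of~$Z(\mX_n)$. The homomorphism $\cyc : \Lbar_{\lambda(a)} \mapsto Z(\lambda(a))$ is an isomorphism, and $\cyc(F_a) - \mC_a$ is a combination of the $\mC_{a'}$ with $a' \prec a$.
\end{thm}
\begin{proof}
Fix the lifts~$\lambda(a)$. By Theorem~\ref{minimalweight}(2), the stack $\overline{\mX}{}^{\lambda(a)}$ is smooth at~$\rhobar_a$. So exactly one of its components passes through~$\rhobar_a$, and this component has multiplicity one. Call it~$\mC_{w(a)}$. By Theorem~\ref{minimalweight}(1),
\begin{equation}\label{support}
\mC_{w(a)} \subset \overline{\mX}{}^\lambda \quad \text{implies} \quad a \preceq \lambda.
\end{equation}
If $w(a) = w(a')$, then~(\ref{support}) gives $a \preceq a'$ and $a' \preceq a$, so $w$ is a permutation of the finite set of Serre weights. Taking $\lambda = \lambda(w(a))$ in~(\ref{support}) gives $a \preceq w(a)$ for all~$a$. Hence $w$ is the identity.

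This proves the first assertion, since the lifts were arbitrary. So the matrix expressing the $Z(\lambda(a))$ in terms of the~$\mC_a$ is unitriangular for~$\preceq$. By Lemma~\ref{Weyl}, the same is true of the matrix expressing the $\Lbar_{\lambda(a)}$ in terms of the~$F_a$. The remaining assertions follow.
\end{proof}

\begin{cor}\label{weightzero}
The stack $\overline{\mX}{}^\lambda$ is irreducible and generically reduced if $\lambda = 0$. The same holds if $p>2$ and $\lambda_{j,1} - \lambda_{j,n} \leq 1$ for all~$j$.
\end{cor}
\begin{proof}
It suffices to show that $a \preceq \lambda$ only if $\lambda$ lifts~$a$. For $\lambda = 0$ this follows from Lemma~\ref{height}. In the second case, take $b$ as in~(\ref{order}), and let $m$ be the maximum of the $b_{j,1} - b_{j,n}$. Then $pm \leq 1 + m$, so $m = 0$ and $b$ is central. Now each~$\lambda_j$ is minimal for the dominance order, so~(\ref{order}) is an equality.
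\end{proof}

For any~$\rhobar$, pulling back cycles along a versal morphism gives a homomorphism from $Z(\mX_n)$ to the group of cycles on~$R^\square_{\rhobar}/\varpi$. It takes the cycle of a potentially crystalline or potentially semistable stack to that of the corresponding lifting ring \cite[Section~8.3]{EG23}. Write $\cyc_{\rhobar}$ for its composite with~$\cyc$.

\begin{cor}\label{alltypes}
Let $\tau$ be any inertial type and $\lambda$ any Hodge type, and write $R^{\tau,\lambda}_{\rhobar}$ for the potentially crystalline lifting ring. There is a unique $\Sigma \in R(\GL_n(\mbf))$ such that $Z(R^{\tau,\lambda}_{\rhobar}/\varpi) = \cyc_{\rhobar}(\Sigma)$ for all~$\rhobar$. The same holds for potentially semistable lifting rings.
\end{cor}
\begin{proof}
Existence follows from the surjectivity of~$\cyc$. By Theorem~\ref{minimalweight}, the Hilbert--Samuel multiplicities of the cycles $\cyc_{\rhobar_a}(\Lbar_{\lambda(a')})$ form a unitriangular matrix, and this gives uniqueness.
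\end{proof}

The Breuil--M\'ezard conjecture is then the assertion that $\Sigma$ is the reduction of the locally algebraic type attached to~$(\tau, \lambda)$.

\paragraph{Central division algebras.}
Let $D$ be a central division algebra over~$F$ of degree~$n$, with residue field~$\mathbf{d}$. To a discrete series inertial type~$\tau$ and a Hodge type~$\lambda$, the paper~\cite{Dot} attaches three objects: a representation $\sigma_D(\tau,\lambda)$ of~$\mO_D^\times$, a virtual representation $\sigma^+(\tau,\lambda)$ of~$\GL_n(\mO_F)$, and a discrete series lifting ring $R^{\mathrm{ds}}_{\rhobar}(\tau,\lambda)$. The last two carry the subscript $\mathfrak{P}_{\min}$ there. It also constructs a homomorphism
\begin{displaymath}
\JL_p : R(\mathbf{d}^\times) \to R(\GL_n(\mbf)) \quad \text{with} \quad \JL_p(\sigmabar_D(\tau,\lambda)) = \sigmabar^+(\tau,\lambda).
\end{displaymath}
By \cite[Section~5]{Dot}, the Brauer character of $\JL_p(\Sigma)$ vanishes on the classes that do not meet~$\mathbf{d}^\times$. Its value at $x \in \mathbf{d}^\times$ is a nonzero constant, depending on~$x$, times the sum of the Brauer character of~$\Sigma$ over the Galois conjugates of~$x$. So $\JL_p(\Sigma) = 0$ if and only if the Galois average of~$\Sigma$ is zero. In other words, the kernel of~$\JL_p$ is spanned by the elements $\chi - \chi^q$, for $\chi$ a character of~$\mathbf{d}^\times$.

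\begin{thm}\label{division}
Assume the geometric Breuil--M\'ezard conjecture for~$\GL_n(F)$, in the following form. For each~$\rhobar$ there is a homomorphism from $R(\GL_n(\mbf))$ to the group of cycles on $R^\square_{\rhobar}/\varpi$ that sends every $\Lbar_\lambda$ to $Z(R^\lambda_{\rhobar}/\varpi)$ and every $\sigmabar^+(\tau,\lambda)$ to $Z(R^{\mathrm{ds}}_{\rhobar}(\tau,\lambda)/\varpi)$. Then, for any finite family of pairs $(\tau_i,\lambda_i)$ and integers~$n_i$, the following are equivalent.
\begin{enumerate}
\item $\sum_i n_i Z(R^{\mathrm{ds}}_{\rhobar}(\tau_i,\lambda_i)/\varpi) = 0$ for all~$\rhobar$.
\item The Hilbert--Samuel multiplicity of this cycle is zero for each of the finitely many representations~$\rhobar_a$.
\item $\sum_i n_i\,\sigmabar_D(\tau_i,\lambda_i)$ is an integral combination of the elements $\chi - \chi^q$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\Sigma = \sum_i n_i\,\sigmabar^+(\tau_i,\lambda_i)$. By the description of the kernel of~$\JL_p$, condition~(3) says that $\Sigma = 0$. So (3) implies~(1), which is the implication proved in~\cite{Dot}, and (1) clearly implies~(2).

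Let $\mu_a : R(\GL_n(\mbf)) \to \bZ$ be the composite of the given homomorphism at~$\rhobar_a$ with the Hilbert--Samuel multiplicity. By Theorem~\ref{minimalweight} the matrix $(\mu_a(\Lbar_{\lambda(a')}))_{a,a'}$ is unitriangular, so the~$\mu_a$ have no common kernel. Condition~(2) says that $\mu_a(\Sigma) = 0$ for all~$a$, and therefore it implies that $\Sigma = 0$.
\end{proof}

\end{document}
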